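\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\J}{\mathcal J}
\newcommand{\e}{\epsilon}
\newenvironment{claim}[1]{\par\medskip\noindent\textbf{#1}\par\nopagebreak\noindent\itshape}{\par\medskip}
\newcommand{\step}[1]{\par\smallskip\noindent\textit{#1}\ }

\begin{document}
\title{An isomorphism theorem in infinite measure spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two aperiodic, null recurrent Markov shifts are isomorphic if and only if they have a joining and equal Krengel entropy. A joining exists when their intrinsic weights are asymptotic at a logarithmic rate. The theorem extends to Gibbs--Markov towers, each of which turns out to be isomorphic to a Markov shift. The planar periodic Lorentz gas with finite horizon is isomorphic to a random walk on $\Z^2$, and the corresponding Lorentz tube is isomorphic to Hopf's example.
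\end{abstract}
\maketitle

\section*{\S0 Introduction: the isomorphism problem}

Hopf's example [H], the prototype of mixing in infinite measure, is the Markov shift of a reflected random walk ([Kri]). Its correlations decay like $u_n=\sqrt{2/\pi n}$, but only for topologically nice sets. In [A1], Aaronson gave this behaviour an isomorphism invariant form, rational weak mixing. The weight $u$ then becomes an invariant, up to the relation
$$u\approx u'\quad\iff\quad \sum_{k\le n}|u_k-u_k'|=o\Big(\sum_{k\le n}u_k\Big).$$

We take up the converse question: when are two such transformations isomorphic? For probability spaces, entropy classifies the Bernoulli shifts ([O]) and the mixing Markov shifts ([FO]), and dispersing billiards are Bernoulli ([GO]).

In infinite measure, the closest earlier results known to us are those of Aaronson and Keane [AK] and Aaronson, Liggett and Picco [ALP]. They proved that random walks on $\Z$, and likewise on $\Z^2$, are isomorphic under moment conditions. Their sufficient condition is an identity $uv=u'v'$ between renewal sequences, with $v,v'$ positive recurrent. For Lorentz gases, the K-property is proved in [CL].

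We give a necessary and sufficient condition. Any two probability preserving transformations have a joining, the product measure. In infinite measure, having a joining is a real restriction, called \emph{similarity} ([A], chapter 3). We show that similarity and entropy together classify the aperiodic, null recurrent Markov shifts. The classification extends to the usual smooth examples and identifies them with Markov shifts.

The difficulty is that changing one long excursion displaces everything after it, and return times obey no law of large numbers that could repair this. We therefore never alter the large scale structure of a given joining. We sample it at sparse random times, most of them common to the two systems, and recode only between these times.

Several ingredients are borrowed. Skeletons and fillers go back to Keane and Smorodinsky [KS]. The category argument in a space of joinings is due to Burton and Rothstein (see [BKS]). The random code in \S4 is a standard device of information theory (see [HV]). Relative Ornstein theory was already used in [AK].

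\subsection*{Organization of the paper}
Definitions are in \S1 and the results in \S2. In \S3 we study the blocks cut out by random marks, and in \S4 we use them to prove the basic proposition 0. Theorems A and D, on Gibbs--Markov towers, are proved in \S5. The similarity criterion, theorem B, is proved in \S6. Skew products and the Lorentz gas are treated in \S7, and \S8 has closing remarks.

\section*{\S1 Definitions and preliminaries}

\subsection*{Notation and basics}
A \emph{system} is an invertible, conservative, ergodic, measure preserving transformation of a standard, infinite, $\sigma$-finite measure space. We name a system by its space, and write $T$ for the transformation and $m$ for the measure. Factor maps and isomorphisms preserve $m$. The words \emph{up to scale} allow $m$ to be multiplied by a constant first.

We write $S_nf=\sum_{k<n}f\circ T^k$. For signed measures, $\|\cdot\|$ is the total variation norm, which is the $\ell^1$ norm on a countable set. We put $\omega(t)=t(1+\log\frac1t)$ for $0\le t\le 1$.

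\subsection*{Joinings and similarity}
Consider the measures $\lambda$ on $X\times Y$ whose marginals are at most $m_X$ and $m_Y$. They form a compact metrizable space for the topology generated by the maps $\lambda\mapsto\lambda(C\times D)$, where $m(C),m(D)<\infty$.

Such a $\lambda$ is a \emph{joining} if it is $T\times T$-invariant and its marginals equal $m_X$ and $m_Y$. Joinings are conservative. They form a $G_\delta$ subset, hence a Polish space $\J(X,Y)$. We call $X$ and $Y$ \emph{similar} if $\J(X,Y)\neq\emptyset$.

A joining of factors of $X$ and $Y$ lifts, by relative products, to a joining of $X$ and $Y$. For the same reason similarity is transitive.

\subsection*{Entropy}
The \emph{Krengel entropy} is $h(Y)=m(F)h(T_F)$, where $0<m(F)<\infty$ and $T_F$ is the induced probability preserving map ([Kre]). If $Y_0$ is a factor of $Y$ and $F$ is $Y_0$-measurable, the relative entropy is $h(Y|Y_0)=m(F)h(T_F|Y_0)$. It does not depend on $F$, and it is additive along chains of factors ([DR]).

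We use the relative Sinai theorem ([Tho]; see [S] for an arbitrary base), applied to $T_F$.

\begin{claim}{(RS)}
Let $\mathbf q$ be a probability vector with $m(F)H(\mathbf q)\le h(Y|Y_0)$. Then the visits to $F$ have a $Y$-measurable labelling which is i.i.d.\ with law $\mathbf q$ and independent of $Y_0$.
\end{claim}

\subsection*{Towers}
Let $(\xi_n)_{n\in\Z}$ be a stationary sequence of \emph{letters} from a countable alphabet. It is \emph{Gibbs--Markov} if the conditional probabilities $G(a|x)=\PP(\xi_0=a\,|\,\xi_1=x_1,\xi_2=x_2,\dots)$ are positive and there are $C>0$, $\theta<1$ with
$$|\log G(a|x)-\log G(a|x')|\le C\theta^k\quad\text{when }x_i=x_i'\text{ for }1\le i\le k\quad(k\ge0).$$
Such a sequence has bounded distortion: for some $C$ and all words $w$,
\begin{equation}\tag{1.1}
C^{-1}\le\frac{\PP(\xi_1\cdots\xi_K=w\mid\text{all other letters})}{\PP(\xi_1\cdots\xi_K=w)}\le C .
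\end{equation}

Give each letter $a$ a height $r(a)\in\N$. The tower over the shift with height function $r(\xi_0)$ is a \emph{Gibbs--Markov tower}. Its base $A$ may have any finite positive mass. The tower is \emph{aperiodic} if the heights have greatest common divisor 1.

The towers over i.i.d.\ letters are exactly the irreducible, recurrent \emph{Markov shifts}: take as letters the excursions from a state. The \emph{intrinsic weight} of such a tower is, as in [A1],
$$u_n=\frac{m(A\cap T^{-n}A)}{m(A)^2},\qquad\text{and we put}\quad a_u(n)=\sum_{k=1}^nu_k.$$

\subsection*{Hidden Markov processes}
A \emph{process} is a system given as a shift over a countable set of symbols, together with a set $F$, $0<m(F)<\infty$, determined by the zeroth symbol. It is \emph{hidden Markov} if it is the symbol-by-symbol image of an aperiodic Markov shift, its \emph{cover}. It has \emph{finite type} if the partition of $F$ according to the word read before the next visit to $F$ has finite entropy. Both properties survive recoding by finite windows.

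For a process $Y$ of finite type, the Shannon--McMillan--Breiman theorem for $T_F$ gives
\begin{equation}\tag{1.2}
\frac{-\log m[y_0\cdots y_n]}{S_n1_F(y)}\longrightarrow\frac{h(Y)}{m(F)}\quad\text{a.e.}
\end{equation}
Indeed, the cylinder lies between the one formed by the excursions from $F$ that meet $[0,n]$ and the one formed by those contained in $[0,n]$.

\subsection*{Admissible systems}
Call a system $Y$ \emph{admissible} if, for every $\eta>0$ and every finite list of sets of finite measure, it has a hidden Markov factor $Y_0$ such that:
\begin{itemize}
\item each listed set is within $\eta$, in measure, of a $Y_0$-measurable set;
\item if $h(Y)=\infty$, then $h(Y|Y_0)>1/\eta$;
\item if $h(Y)<\infty$, then $Y_0$ has finite type and $0<h(Y|Y_0)<\eta$.
\end{itemize}

\subsection*{Skew products}
Let $S$ be an invertible, probability preserving map of a space $M$, with a finite generating partition $\beta$. Let $\psi:M\to\Z^d$ have mean zero and be constant on the elements of $\beta$. We say that $(S,\psi)$ is \emph{modelled by a Young tower} if $S$ is a factor of a Gibbs--Markov tower such that:
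\begin{itemize}
\item the height has an exponential tail;
\item the element of $\beta$ is a function of the current letter and the level;
\item the vectors $(r(a),\psi(a))$ generate $\Z^{1+d}$, where $\psi(a)$ is the sum of $\psi$ along the column over $a$.
\end{itemize}
The \emph{skew product} is the map $(x,z)\mapsto(Sx,z+\psi(x))$ of $M\times\Z^d$.

\section*{\S2 Results}

\begin{claim}{Proposition 0 (admissible systems)}
Let $X$ and $Y$ be similar admissible systems. If $h(X)\le h(Y)$, then $X$ is a factor of $Y$. If $h(X)=h(Y)$, then $X$ and $Y$ are isomorphic, and the isomorphisms form a residual subset of $\J(X,Y)$.
\end{claim}

\begin{claim}{Theorem A (isomorphism)}
Two aperiodic Gibbs--Markov towers of infinite measure are isomorphic if and only if they are similar and have the same Krengel entropy, finite or infinite. In particular this holds for aperiodic, null recurrent Markov shifts.
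\end{claim}

By \S2 of [A1], isomorphic rationally weakly mixing transformations have $u\approx u'$. For Markov shifts, a slow rate in this relation already gives similarity. No regularity of the weights is needed.

\begin{claim}{Theorem B (similarity)}
Two null recurrent Markov shifts are similar if their intrinsic weights satisfy, for some $\gamma>2$,
$$\frac1{a_u(n)}\sum_{k=1}^n|u_k-u_k'|=O\big((\log a_u(n))^{-\gamma}\big).$$
\end{claim}

\begin{claim}{Corollary C (power laws)}
Among Markov shifts with $u_n=cn^{-\alpha}\big(1+O((\log n)^{-3})\big)$, where $c>0$ and $0<\alpha\le1$, the pair $(\alpha,ch)$ is a complete invariant for isomorphism up to scale. Here $h$ is the Krengel entropy.
\end{claim}

\begin{claim}{Theorem D (Markov models)}
Every aperiodic Gibbs--Markov tower of infinite measure is isomorphic to a Markov shift.
\end{claim}

This covers the natural extensions of Boole's transformation and of the infinite measure Pomeau--Manneville maps (see [Tha] for their induced maps).

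\begin{claim}{Theorem E (skew products)}
Let $d=1$ or $2$, and let $(S,\psi)$ be modelled by a Young tower. Up to scale, the skew product is isomorphic to the Markov shift of the lazy simple random walk on $\Z^d$. If $d=1$, it is also isomorphic to Hopf's example.

In particular, up to scale, the collision map of a planar periodic Lorentz gas with finite horizon is isomorphic to the lazy simple random walk on $\Z^2$, and that of the corresponding tube is isomorphic to Hopf's example.
\end{claim}

\section*{\S3 Random blocks}

\begin{claim}{Lemma 3.1}
Let $\lambda$ be a joining of hidden Markov processes $X$ and $Y$. Let $f\in L^1(X)$ and $f'\in L^1(Y)$ be non-negative with integral one. Then
$$S_nf'/S_nf\to1\quad\lambda\text{-a.e.},\qquad \|S_n(f-f')\|_{L^1(\lambda)}=o(n).$$
\end{claim}

\begin{proof}
Lifting $\lambda$, we may assume that $X$ is a Markov shift, and so rationally ergodic. By theorem 3.3.1 of [A] there are $n_k\to\infty$ and $b_k>0$ with
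$$\frac1K\sum_{k\le K}\frac{S_{n_k}f}{b_k}\to1\quad\text{a.e.}$$
By Hopf's ratio theorem, $S_nf'/S_nf$ converges $\lambda$-a.e.\ to an invariant function $\varrho$, and $\int\phi f'\,d\lambda=\int\phi\varrho f\,d\lambda$ for every bounded invariant $\phi$. Hence $\frac1K\sum_{k\le K}S_{n_k}f'/b_k\to\varrho$. So $\varrho$ is an invariant function on $Y$. It is therefore constant, and the constant is 1.

It follows that $f-f'$ annihilates the bounded invariant functions. By the Hahn--Banach theorem it is an $L^1(\lambda)$-limit of coboundaries, which gives the second claim.
\end{proof}

\subsection*{Marks}
Let $Y$ be hidden Markov, with cover $\hat Y$. Let $g\ge0$ be a function of the zeroth symbol of $Y$, taking finitely many values, with $\int g\,dm=1$. For small $p>0$, \emph{mark} each time $n$ independently with probability $pg(y_n)$. The event that time 0 is marked has measure $p$.

Let $P_p$ and $E_p$ denote probability and expectation conditional on this event, and let $\ell$ be the time of the next mark. The path on $[0,\ell]$ is the \emph{block}. Its law is
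\begin{equation}\tag{3.1}
P_p(\hat y_0\cdots\hat y_\ell)=g(y_0)\,m[\hat y_0\cdots\hat y_\ell]\;pg(y_\ell)\prod_{0<i<\ell}(1-pg(y_i)).
\end{equation}
The same formula holds for the word $y_0\cdots y_\ell$. Kac's formula gives $pE_p(S_\ell f)=\int f\,dm$.

The \emph{skeleton} consists of the marked times and the states of $\hat Y$ at these times. Given the skeleton, the blocks are independent. The law of each is (3.1) conditioned on its length $\ell$ and its \emph{ends} $e=(\hat y_0,\hat y_\ell)$. We call this law the \emph{bridge}.

Fix $N\ge1$. The \emph{middle} of the block is the word $y_N\cdots y_{\ell-N}$. It is defined when $\ell>2N$, and $P_p(\ell>2N)\to1$ as $p\to0$. Let $\mu_Y$ be its law.

\begin{claim}{Lemma 3.2}
{\rm(i)} If $0\le f\in L^1(Y)$, then $pS_\ell f$ converges in law, as $p\to0$, to an exponential variable with mean $\int f\,dm$. For any events $B_p$ with $\limsup P_p(B_p)\le t$,
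$$\limsup_{p\to0}E_p(1_{B_p}\,pS_\ell f)\le\omega(t)\int f\,dm .$$
{\rm(ii)} $\displaystyle\lim_{N\to\infty}\limsup_{p\to0}E_p\big\|\operatorname{Law}(\text{middle}\mid e,\ell)-\operatorname{Law}(\text{middle}\mid\ell)\big\|=0.$

\noindent{\rm(iii)} If $Y$ has finite type, then $-\log\mu_Y(\text{middle})/S_\ell g\to h(Y)$ in probability as $p\to0$.
\end{claim}

\begin{proof}
(i) We have $P_p(\ell>n\mid y)=\prod_{i=1}^n(1-pg(y_i))$. So $\ell\to\infty$ in probability, and $pS_\ell g$ converges in law to a standard exponential variable $\mathcal E$. Hopf's theorem gives the limit law of $pS_\ell f$. The means converge by Kac's formula, so these variables are uniformly integrable. Finally, $\EE(\mathcal E1_B)\le\omega(\PP(B))$ for every event $B$.

(ii) Fix words $v=v_0\cdots v_N$ and $w=w_0\cdots w_N$ of $\hat Y$, and put $f=g(w_N)1_{[w]}$. By (3.1), the probability that $\ell>2N$ and the block begins with $v$ and ends with $w$ is
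$$(1+o(1))\,g(v_0)m[v]\ \EE_{v_N}\Big(p\sum_{n\ge1}f(T^n\hat y)\prod_{0<i<n}(1-pg(y_i))\Big).$$
Here $\EE_{v_N}$ refers to the chain started at $v_N$. If $f$ is replaced by $g$, the expression in the large brackets equals 1. By Hopf's theorem and summation by parts, the expression itself therefore tends a.s.\ to $\int f\,dm$.

By Fatou's lemma, the lower limit of our probability is at least $g(v_0)m[v]\cdot g(w_N)m[w]$. These numbers sum to one over $(v,w)$, so they are the limits, in total variation. Thus the first and last $N$ steps of the block become independent. They are distributed as the chain and the reversed chain, each started from the law $g\,dm$.

Orey's theorem [Or] says that for an irreducible, aperiodic, recurrent chain, the distributions at time $N$ from any two initial laws differ by $o(1)$ in total variation. Apply it to both chains. It follows that the joint law of $(\hat y_N,\hat y_{\ell-N})$ and $e$ differs from the product of its marginals by an amount which vanishes as $p\to0$ and then $N\to\infty$.

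By (3.1), the middle is independent of $e$ given $(\hat y_N,\hat y_{\ell-N})$. So the same bound holds for the middle and $e$. Since $\ell$ is a function of the middle, conditioning on $\ell$ at most doubles the bound.

(iii) By (3.1), (1.2), (i) and Hopf's theorem, the claim holds with $P_p(y_0\cdots y_\ell)$ in place of $\mu_Y(\text{middle})$. The ratio of these two numbers is the conditional probability, given the middle, of the $2N$ remaining symbols. By the proof of (ii), those symbols have a tight family of laws. Hence the ratio is bounded away from zero in probability.
\end{proof}

\section*{\S4 Proof of proposition 0}

The next proposition perturbs a joining so that a prescribed set in $X$ can almost be read from the other system.

\begin{claim}{Proposition 4.1}
Let $X$ and $Y$ be hidden Markov processes, let $\lambda\in\J(X,Y)$, and let $\tilde Y$ be a system with factor $Y$. Let $C,C_1,\dots,C_k\subset X$ and $D_1,\dots,D_k\subset D\subset Y$ have finite measure, with $m(D)>0$. Assume one of the following:
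\begin{itemize}
\item[$(\infty)$] $h(\tilde Y|Y)>m(D)\log4$;
\item[{\rm(f)}] $X$ and $Y$ have finite type, $h(X)<h(Y)$ and $h(\tilde Y|Y)>0$.
\end{itemize}
Then for each $\e>0$ there are $\lambda'\in\J(X,\tilde Y)$ and $C'\subset\tilde Y$ with
$$\max_i|\lambda'(C_i\times D_i)-\lambda(C_i\times D_i)|<\e,\qquad \lambda'\big((C\times D)\,\triangle\,(X\times C')\big)<\e .$$
\end{claim}

\begin{proof}
By approximation we may assume that all the given sets depend on finitely many coordinates. Lift $\lambda$ to the covers, and fix a small $\delta>0$.

\step{Step 1: common marks.} By lemma 3.1 we can choose $n$ so that the functions
$$g=\frac{S_n1_{F_X}}{n\,m(F_X)},\qquad g'=\frac{S_n1_{F_Y}}{n\,m(F_Y)}$$
satisfy $\|g-g'\|_{L^1(\lambda)}<\delta$. Recode so that $g$, $g'$ and the given sets depend only on the zeroth symbol. Choose $N$ so that the upper limit in lemma 3.2(ii) is below $\delta$ for both processes. From now on, $o(1)$ refers to $p\to0$.

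Let $(U_n)$ be i.i.d.\ uniform on $[0,1]$, independent of both processes. Mark $n$ in $X$ if $U_n<pg(x_n)$, and in $Y$ if $U_n<pg'(y_n)$. A block is \emph{common} if its time interval is a block of both processes.

The event that time 0 is marked in just one process has measure below $p\delta$. Each such time spoils at most two blocks of either process. So in either process, a block is common with probability at least $1-2\delta$.

Let $\kappa(x,y)$ be $p^{-1}$ times the measure of the event that a common block begins at time 0 and has middles $x$ and $y$. The marginals of $\kappa$ satisfy
$$\kappa_X\le\mu_X,\qquad\kappa_Y\le\mu_Y,\qquad\|\kappa\|\ge1-2\delta-o(1).$$
Define
$$Z(y)=p\,\#\{n:y_n\in D\},\qquad\Phi_i(x,y)=p\,\#\{n:x_n\in C_i,\ y_n\in D_i\}\le Z(y).$$
By Kac's formula and lemma 3.2(i),
\begin{equation}\tag{4.1}
|\lambda(C_i\times D_i)-\kappa(\Phi_i)|\le m(D)\,\omega(2\delta)+o(1).
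\end{equation}

In case $(\infty)$ we also give each visit of $Y$ to $D$ an independent, uniform \emph{label} in $\{1,2,3,4\}$. We regard the labels as part of the word $y$. Lemma 3.2(i) and (ii) are unaffected.

\step{Step 2: a block code.} Let $\zeta(x,y)$ be the list of the values $1_C(x_n)$ at the positions $n$ with $y_n\in D$. We construct a measure $\kappa'$, on pairs of words of equal length, such that:
\begin{itemize}
\item[(a)] $\kappa'_Y\le\kappa_Y$, and the marginals of $\kappa'$ are within $o(1)$ of those of $\kappa$;
\item[(b)] $\kappa'(\Phi_i)=\kappa(\Phi_i)+o(1)$ for each $i$;
\item[(c)] there is a function $\phi$ with $\kappa'\{\zeta(x,y)\ne\phi(y)\}=o(1)$.
\end{itemize}

In case $(\infty)$, fix the unlabelled word $y$, and let $n$ be its number of visits to $D$. The conditional law of $\zeta$ lives on $2^n$ points. It is therefore within $2^{-n}$ of the image of the uniform law on the $4^n$ labellings under a suitable map $\phi$. Keep the conditional law of $x$ and that of the labels, but couple them so that $\zeta=\phi$ except with probability at most $2^{-n}$. Since $n\to\infty$ in probability, this defines the required $\kappa'$.

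In case (f), lemma 3.1 shows that $S_\ell g/S_\ell g'\to1$ in probability on common blocks. By lemma 3.2(i) and (iii) and the inequality $h(X)<h(Y)$, the set of pairs with
$$\mu_Y(y)\le p\,\mu_X(x)\quad\text{and}\quad Z(y)\le p^{-1/4}$$
carries all but $o(1)$ of the mass of $\kappa$. Let $\kappa^0$ be the restriction of $\kappa$ to this set. By uniform integrability, $\kappa^0(\Phi_i)=\kappa(\Phi_i)+o(1)$.

Independently for each $y$, draw a word $\chi(y)$ from the law $\kappa^0(\,\cdot\mid y)$, and put
$$\kappa'=\sum_y\kappa^0_Y(y)\,\delta_{(\chi(y),y)}.$$
This random measure has mean $\kappa^0$, and
$$\operatorname{Var}\kappa'_X(x)\le\sum_y\kappa^0_Y(y)\kappa^0(x,y)\le p\,\mu_X(x)^2,$$
$$\operatorname{Var}\kappa'(\Phi_i)\le\sum_y\kappa^0_Y(y)^2Z(y)^2\le\sqrt p .$$
In particular $\EE\|\kappa'_X-\kappa^0_X\|\le\sqrt p$. So some choice of $\chi$ gives (a) and (b). Property (c) holds with $\phi(y)=\zeta(\chi(y),y)$.

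\step{Step 3: a new joining.} Keep the joint law of the two skeletons and discard everything else. Given the skeletons, we refill the blocks independently, each from its bridge, except that the two bridges over a common block are coupled.

Consider a common block with length $\ell$ and ends $e_X$, $e_Y$. Let $d_X$ be the distance between $\operatorname{Law}(\text{middle}\mid e_X,\ell)$ and $\kappa'_X(\,\cdot\mid\ell)$, and define $d_Y$ likewise. Gluing maximal couplings onto $\kappa'(\,\cdot\mid\ell)$, we couple the two bridges so that the law of the pair of middles is within $d_X+d_Y$ of $\kappa'(\,\cdot\mid\ell)$. If $\kappa'$ does not charge the length $\ell$, we couple the bridges independently.

The rule commutes with the shift. Given both skeletons, the blocks of each process are independent bridges. So we obtain a joining $\lambda'$ of the two marked processes, with the labels in case $(\infty)$.

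Define $\kappa''$ from $\lambda'$ as $\kappa$ was defined from $\lambda$. On common blocks, the distribution of $(e_X,\ell)$ is dominated by its distribution under $P_p$. By (a), the length distribution of common blocks is within $o(1)$ of that of $\kappa'$. Hence the integral of $d_X$ over the common blocks is at most
$$\delta+2\|\kappa'_X-\mu_X\|+o(1)\le5\delta+o(1).$$
The same holds for $d_Y$. Therefore
\begin{equation}\tag{4.2}
\|\kappa''-\kappa'\|\le10\delta+o(1).
\end{equation}

\step{Step 4: the two estimates.} The $Y$-marginals of $\kappa'$ and $\kappa''$ are both at most $\mu_Y$, and $0\le\Phi_i\le Z$. So (4.2) and lemma 3.2(i) give
$$|\kappa''(\Phi_i)-\kappa'(\Phi_i)|\le m(D)\,\omega(10\delta)+o(1).$$
The estimate (4.1) also holds for $\lambda'$ and $\kappa''$. Together with (b), this gives the first assertion when $\delta$, and then $p$, are small.

Let $C'$ be the event that $y_0\in D$, that time 0 lies in the middle of its $Y$-block, and that $\phi$ of this middle has the entry 1 at time 0. This event depends only on $Y$, its marks and its labels. By (c) and (4.2), with probability at least $1-12\delta-o(1)$ a $Y$-block is common and $\phi$ predicts $\zeta$ correctly. By Kac's formula and lemma 3.2(i),
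$$\lambda'\big((C\times D)\,\triangle\,(X\times C')\big)\le m(D)\,\omega(12\delta)+o(1).$$

\step{Step 5: finding the marks inside $\tilde Y$.} In case $(\infty)$, (RS) realizes the labels as functions on $\tilde Y$, independent of $Y$, and leaves some positive relative entropy unused. In case (f) there are no labels, and $h(\tilde Y|Y)>0$.

The marks of $Y$ are determined by $Y$ and by i.i.d.\ variables attached to the visits to $\{g'>0\}$, a set of finite measure. These variables record which of the finitely many values of $pg'$ exceed $U_n$. Their entropy tends to zero with $p$. So for small $p$, (RS) realizes them too, independently of $Y$ and the labels.

Thus the marked and labelled process is a factor of $\tilde Y$. Lifting $\lambda'$ to $\tilde Y$ finishes the proof.
\end{proof}

\begin{proof}[Proof of proposition 0]
Assume $h(X)\le h(Y)$. For $C\subset X$ of finite measure and $\e>0$, let $\mathcal U(C,\e)$ be the set of $\lambda\in\J(X,Y)$ for which some $C'\subset Y$ of finite measure satisfies
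$$m(C)+m(C')-2\lambda(C\times C')<\e .$$
This set is open. We show that it is dense.

Fix $\lambda$, and a neighbourhood of it specified by sets $C_i\times D_i$. Choose $D\supset\bigcup_iD_i$ of finite measure so that $\lambda(C\times D)$ is close to $m(C)$, and add $C\times D$ to the list. Choose hidden Markov factors $X_0$ and $Y_0$ which approximate all these sets closely. By admissibility we can arrange the following.
\begin{itemize}
\item If $h(Y)=\infty$, then $h(Y|Y_0)>(m(D)+1)\log4$.
\item If $h(Y)<\infty$, then both factors have finite type and, choosing $X_0$ first, $h(X_0)<h(Y_0)<h(Y)$.
\end{itemize}
Apply proposition 4.1 to $X_0$, $Y_0$ and the projection of $\lambda$, with $\tilde Y=Y$. Lift the resulting joining to $X\times Y$. Replacing a set by its approximation changes the measure of a rectangle by a small amount, uniformly over all joinings. So the lift lies in the given neighbourhood and in $\mathcal U(C,\e)$.

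Let $C$ run through a countable dense family and let $\e=1/n$. By Baire's theorem, for a residual set of joinings every measurable subset of $X$ agrees mod $\lambda$ with a measurable subset of $Y$. Such a joining is the graph of a factor map $Y\to X$.

If the entropies are equal, the same holds with $X$ and $Y$ interchanged. The intersection of the two residual sets consists of graphs of isomorphisms.
\end{proof}

\section*{\S5 Proofs of theorems A and D}

We need the regenerative representation of Gibbs--Markov sequences. The following form is contained in [CFF]; see also [Be] and [La].

\begin{claim}{Lemma 5.1}
A Gibbs--Markov sequence has a stationary extension in which it is cut into i.i.d.\ words. The number of letters in a word has an exponential tail, and every non-empty finite string is a possible word.
\end{claim}

We recall the construction. The numbers $\alpha_k=\inf_{|w|=k}\sum_a\inf_{x\in[w]}G(a|x)$ satisfy $\alpha_0>0$ and $1-\alpha_k=O(\theta^k)$. One generates the sequence from right to left, using i.i.d.\ depths $K_n$ with $\PP(K_n\le k)=\alpha_k$. The letter $\xi_n$ is drawn from a law depending only on $K_n$ and $\xi_{n+1},\dots,\xi_{n+K_n}$. One cuts wherever no letter on the left depends on a letter on the right. Every single letter is then a possible word. Discarding each cut with probability $\frac12$ makes every string possible.

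The tower over these words is a Markov shift $\hat Y$ having the Gibbs--Markov tower $Y$ as a factor. It is aperiodic if $Y$ is.

\begin{claim}{Lemma 5.2}
An aperiodic Gibbs--Markov tower $Y$ of infinite measure is admissible. Its entropy is finite if and only if $H(\xi_0)<\infty$.
\end{claim}

\begin{proof}
The alphabet is infinite, so it has letters $a$ of arbitrarily small probability $q$. Fix a small $\eta>0$, and put $K=\lfloor\eta/q\rfloor$, with $q$ so small that $K\ge2$. Let $O\subset A$ be the event that $\xi_0=a$ and that $w=\xi_1\cdots\xi_K$ does not contain $a$.

By (1.1), $q/2\le\PP(O)\le q$. The conditional law of $w$ given $O$ has density at most $2C$ with respect to its unconditional law. Distinct occurrences of $O$ involve disjoint strings $aw$.

Replace each such string by one new letter, which records only the multiset of its letters and has the same total height. The tower over the new sequence is a factor $Y_0$ of $Y$. Take its base as the set $F$. Its symbol (letter, level) is determined by the level in $\hat Y$ and boundedly many neighbouring words of $\hat Y$. So $Y_0$ is hidden Markov.

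Consider a set on a fixed level of $Y$ determined by $\xi_{-k},\dots,\xi_k$. It differs by $O(k\eta)$ from a $Y_0$-measurable set, namely its part on which none of these letters is replaced. Finite unions of such sets are dense, so $Y_0$ has the approximation property.

Inducing on $O$ gives
\begin{align*}
m(O)\,H(w\mid O,\text{ multiset of }w,\text{ all other letters})&\le h(Y|Y_0)\\
&\le m(O)\sum_{i=1}^KH(\xi_i\mid O).
\end{align*}
By (1.1), every ordering of the multiset has positive conditional probability, so $h(Y|Y_0)>0$.

Suppose that $H(\xi_0)<\infty$. Then $h(Y)<\infty$ and $Y_0$ has finite type. Also $H(\xi_i\mid O)\le2CH(\xi_0)$, so $h(Y|Y_0)=O(\eta)$.

Suppose that $H(\xi_0)=\infty$, and let $R(w)$ be the number of orderings of the multiset. By (1.1), each ordering has conditional probability at most $C^{2K+2}/R(w)$. Hence
$$h(Y|Y_0)\ge m(O)\big(\EE(\log R(w)\mid O)-(2K+2)\log C\big).$$
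Group the alphabet into finitely many classes. Then $R(w)$ is at least the multinomial coefficient of the class counts. By the ergodic theorem and the density bound, the lower limit of $K^{-1}\EE(\log R(w)\mid O)$ as $q\to0$ is at least the entropy of the class of $\xi_0$. That entropy can be made arbitrarily large. Since $Km(O)\ge\eta\,m(A)/4$, we get $h(Y|Y_0)\to\infty$ as $q\to0$. In particular $h(Y)=\infty$.
\end{proof}

\begin{proof}[Proof of theorem A]
An isomorphism preserves entropy, and its graph is a joining. The converse follows from lemma 5.2 and proposition 0.
\end{proof}

\begin{proof}[Proof of theorem D]
By theorem A it suffices to find an aperiodic Markov shift which is similar to $Y$ and has entropy $h(Y)$. If $h(Y)=\infty$, take $\hat Y$.

Otherwise $H(\xi_0)<\infty$. By Abramov's formula, the words of lemma 5.1 have entropy at most $(H(\xi_0)+\log2)/\PP(\text{cut at }0)$. So their total heights are i.i.d.\ with finite entropy. A sum of $k$ such heights has entropy $o(k)$. To see this, describe the sum by the frequencies of finitely many values together with the list of the remaining terms.

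Keep each visit to the base of $\hat Y$ independently with probability $p$, and record only the times of the visits kept. This gives an aperiodic Markov shift similar to $\hat Y$. By the preceding bound, its entropy is $p\cdot o(1/p)$ as $p\to0$.

Since $h(Y)>0$, we can choose $p$ so that this entropy is below $h(Y)$. Attaching i.i.d.\ labels to the visits raises it to exactly $h(Y)$, and preserves similarity.
\end{proof}

\section*{\S6 Proofs of theorem B and corollary C}

\begin{proof}[Proof of theorem B]
Let $X$ and $X'$ be the two shifts, with bases $A$ and $A'$. Give the visits to $A$ i.i.d.\ ranks, so that the set $M_j$ of visits of rank at least $j$ has measure $2^{-j}$ for all $j\ge j_0$. Do the same in $X'$. The ranked systems are again Markov shifts, and it suffices to join them.

A \emph{$j$-block} is the stretch between consecutive visits to $M_j$. Let $\nu_j$ be the law of its length. Define $M'_j$ and $\nu_j'$ likewise, and put $\e_j=\|\nu_j-\nu_j'\|$.

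\step{Step 1: $\e_j=O(j^{-\gamma/2})$.} Put $p=2^{-j}$, and let $v_0=0$ and $v_n=pu_n$ for $n\ge1$. In the convolution algebra, the renewal equation reads $1+v=(1-\nu_j)^{-1}$. Therefore
$$\nu_j-\nu_j'=(v-v')*(1-\nu_j)*(1-\nu_j'),$$
$$p\,a_u(n)\le\sum_{k\ge1}\nu_j([1,n])^k\le\frac1{\nu_j((n,\infty))}.$$
These relations give
$$\e_j\le2\sum_{k\le n}|\nu_j(k)-\nu_j'(k)|+2\nu_j((n,\infty))\le8p\sum_{k\le n}|u_k-u_k'|+\frac2{p\,a_u(n)}.$$
Choose $n$ with $j^{\gamma/2}\le p\,a_u(n)\le j^{\gamma/2}+1$. Then $\log a_u(n)\asymp j$, and both terms are $O(j^{-\gamma/2})$. In particular $\sum_j\omega(2\e_j)<\infty$, if $j_0$ is large.

\step{Step 2: coupling two $J$-blocks.} A $(j+1)$-block consists of $k$ independent $j$-blocks, where $k$ takes each value $i\ge1$ with probability $2^{-i}$. So the laws of its sequence of sub-block lengths in $X$ and in $X'$ differ by at most $2\e_j$.

Fix a large $J$. Couple the lengths of one $J$-block of each system maximally. Whenever two $(j+1)$-blocks have been given the same interval, couple their subdivisions into $j$-blocks maximally, given that length. If the subdivisions agree, continue inside each sub-block, down to $j=j_0$. Sample everything else from its own conditional law, and extend both blocks to two-sided sequences by independent $J$-blocks. This gives a coupling $\Gamma_J$ of the normalized restrictions of the two measures to $M_J$ and $M_J'$.

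The top lengths differ with probability at most $\e_J$. The $(i+1)$-blocks at which the procedure is attempted and fails form a part of mass at most $2\e_i$ of the law of an $(i+1)$-block. For $i\ge j$, the number of $j$-blocks in an $(i+1)$-block is geometric, with mean $2^{i+1-j}$. An event of probability $t$ carries at most a fraction $C\omega(t)$ of the mean of a geometric variable.

Consequently, the expected number of $j$-blocks which the procedure matches inside the top block is at least
$$2^{J-j}(1-\eta_j),\qquad\text{where}\quad\eta_j=C\sum_{i\ge j}\omega(2\e_i)\longrightarrow0 .$$

\step{Step 3: the limit.} Let $\ell$ and $\ell'$ be the two top lengths, and put
$$\lambda_J=2^{-J}\sum_{n\ge0}(T\times T)^n_*\big(\Gamma_J|_{\{\ell=\ell'>n\}}\big).$$
By Kac's formula, the marginals of $\lambda_J$ are at most the measures of the two ranked systems. The sum telescopes under $T\times T$, so $\lambda_J$ differs from its image by at most $2^{1-J}$ in total variation. By step 2,
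$$\lambda_J(M_j\times M_j')\ge2^{-j}(1-\eta_j).$$

Let $\lambda$ be a limit point of $(\lambda_J)$ in the compact space of \S1. It is invariant, and it satisfies the same lower bound for every $j$. By ergodicity, each of its marginals is a constant multiple of the corresponding measure. Each constant lies in $[1-\eta_j,1]$ for every $j$, so $\lambda$ is a joining.
\end{proof}

\begin{proof}[Proof of corollary C]
These shifts are aperiodic and null recurrent. Multiplying $m$ by $t$ divides $u$ by $t$ and multiplies $h$ by $t$. Entropy is an isomorphism invariant, and so is the asymptotic equivalence class of $a_u(n)$ ([A], chapter 3). Hence $(\alpha,ch)$ is invariant up to scale.

Conversely, take two shifts with the same pair, and rescale both so that $c=1$. Their entropies are then equal. The hypothesis of theorem B holds with $\gamma=3$. Apply theorem A.
\end{proof}

\section*{\S7 Skew products and the Lorentz gas}

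\begin{proof}[Proof of theorem E]
Let $Y$ be the skew product. Apply lemma 5.1 to the letters of the Young tower. Each word has a duration $r$ and a displacement $\psi$. By (1.1), lemma 5.1 and the tail condition, $(r,\psi)$ has an exponential moment. Its possible values generate $\Z^{1+d}$, and $\EE\psi=0$.

Let $\hat Y$ be the Markov shift whose state is (word, level, cell $z\in\Z^d$). It has $Y$ as a factor.

\step{Step 1: the weight of $\hat Y$.} Take as base the event that a word begins in the cell $0$. Up to a constant factor, the intrinsic weight is $\int_{[-\pi,\pi]^d}U_n(t)\,dt$, where
$$\sum_{n\ge0}U_n(t)s^n=\frac1{1-\EE(s^re^{it\cdot\psi})}.$$
The values of $(r,\psi)$ generate $\Z^{1+d}$. So for $|s|\le1$ the denominator vanishes only at $(s,t)=(1,0)$. It follows that $U_n(t)$ decays exponentially, uniformly for $t$ outside any neighbourhood of 0.

For small $t$ there is one simple zero near $s=1$, namely
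$$s(t)=\exp\big(\tfrac12Q(t)+O(|t|^3)\big),\qquad Q(t)=\frac{\EE(t\cdot\psi)^2}{\EE r},$$
and $Q$ is positive definite. Thus $U_n(t)=(1/\EE r+O(|t|))s(t)^{-n}$, up to an exponentially small error. Integrating,
\begin{equation}\tag{7.1}
u_n=cn^{-d/2}+O(n^{-(d+1)/2}),\qquad c>0.
\end{equation}
Hence $\hat Y$ is recurrent and aperiodic. It is irreducible because the displacements generate $\Z^d$. So $\hat Y$ and $Y$ are systems.

\step{Step 2: $Y$ is admissible and $h(Y)=\infty$.} Let $Y_k$ be the process which records the element of $\beta$ and the cell $z$ when $|z|\le k$, and a blank otherwise. These factors are hidden Markov and increase to $Y$. It remains to prove that $h(Y|Y_k)=\infty$.

Choose words $w_1,w_2$ whose vectors $(r,\psi)$ are not parallel, and a third word $w_0$. The strings $w_0w_1w_2$ and $w_0w_2w_1$ have the same duration and displacement. They trace different paths of cells. For otherwise the sequences of increments along $w_1$ and $w_2$ would commute under concatenation. They would then be powers of a single sequence, and the two vectors would be parallel.

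Occurrences of these two strings cannot overlap. Let $\mathcal R$ be the factor of $\hat Y$ which forgets which of the two is present, at every occurrence that begins in a cell with $|z|>k'$. For $k'$ large, $Y_k$ is $\mathcal R$-measurable.

Given $\mathcal R$, the forgotten choices are independent fair bits, and $Y$ determines them. They are attached to the visits to a set of infinite measure. Therefore
$$h(Y|Y_k)\ge h(Y\vee\mathcal R\,|\,\mathcal R)=h(\hat Y|\mathcal R)=\infty .$$

\step{Step 3: conclusion.} The lazy simple random walk on $\Z^d$ also satisfies (7.1), by the local limit theorem. So does Hopf's example, with $d=1$; its weight is $2^{-n}\binom n{\lfloor n/2\rfloor}$. These Markov shifts have infinite entropy, and they are admissible by lemma 5.2.

After rescaling to match the constants $c$, theorem B shows that they are similar to $\hat Y$, and hence to $Y$. Proposition 0 gives the isomorphisms.

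\step{Step 4: the Lorentz gas.} Here $S$ is the collision map of a dispersing billiard on the two-torus, with disjoint $C^3$ scatterers of positive curvature and finite horizon. The function $\psi$ is the change of cell for the planar gas, and one coordinate of it for the tube. It has mean zero by time reversal.

Let $\beta$ be the partition into the domains of continuity of $S$. It is a finite generator (see [BD], \S3), and $\psi$ is constant on its elements. Young [Y] constructed an aperiodic Gibbs--Markov tower for $S$, with exponential tail, on which the element of $\beta$ depends only on the letter and the level.

Sz\'asz and Varj\'u [SV] proved that the transfer operator of this tower, twisted by $e^{it\cdot\psi}$, has spectral radius less than one for $t\notin2\pi\Z^d$. A non-trivial character of $\Z^{1+d}$ annihilating every $(r(a),\psi(a))$ would produce an eigenvalue of modulus one for such a $t$, or else contradict aperiodicity. So these vectors generate $\Z^{1+d}$, and $(S,\psi)$ is modelled by a Young tower.
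\end{proof}

\section*{\S8 Closing remarks}

A Markov shift is similar to the factor which records only its visits to a state. So its similarity class depends only on its intrinsic weight, and theorem A says that the rest of the chain matters only through its entropy.

We have not found an explicit condition on two arbitrary weights that is both necessary and sufficient for similarity. The proof of theorem B uses only the convergence of $\sum_j\omega(2\e_j)$. We do not know whether some summability of this kind is necessary.

Two further questions remain. Is every $\sigma$-finite factor of an aperiodic, null recurrent Markov shift admissible? And is there a version of theorem A for flows? The latter would be the natural tool for comparing geodesic flows on abelian covers with Brownian motion.

\end{document}
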